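\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}

\title[Stirring a perfect fluid]{Stirring a perfect fluid: a converse to Kelvin's theorem and exponential mixing by one rigid ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\qedremark}{\hfill $\diamond$}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
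\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
In this paper, we determine which states of a perfect fluid can be approached by moving its boundary, when no fluid crosses the boundary and no body force acts.
Kelvin's circulation theorem confines the velocity to a coadjoint orbit.
We prove that this is the only obstruction, for all smooth planar flows and, in higher dimensions, for smooth flows with compactly supported vorticity.
It is enough to flex a small patch of the wall of any container with connected boundary, or to shake a rigid ball near the center of a round container.
We regard the fluid as a principal bundle over the shapes of its domain, and show that the holonomy group of potential flow is dense in the volume-preserving diffeomorphisms isotopic to the identity.
We close by showing that the ball, moving at bounded speed, can drive a smooth Euler flow which mixes passive scalars at an exponential rate.
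\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study a perfect fluid which is stirred by its boundary.
The fluid fills a domain $F_t\subset\R^d$, $d\ge2$, whose motion we prescribe, and its velocity satisfies
\begin{equation}\label{eq:euler}
\partial_tu+u\cdot\nabla u=-\nabla p,\qquad \nabla\cdot u=0,\qquad u\cdot n=V\ \text{ on }\partial F_t,
\end{equation}
where $V$ is the normal velocity of the boundary.
We ask which velocity fields, and which arrangements of the particles, can be produced by the time the domain has returned to its initial shape.

\subsection{The bundle picture for stirring}

The question goes back to Kelvin \cite{Tho80}.
He observed that operations on the boundary carry the vorticity along with the particles but can change the energy, and he used them informally to raise or lower the energy at given vorticity.
In the language of Arnold \cite{Arn66}, the velocity stays on a coadjoint orbit of the group of volume-preserving diffeomorphisms.
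Whether stirring can approach every point of the orbit has, as far as we know, remained open.

Our starting point is the paper of Jacobs and Vankerschaver \cite{JV12}, who describe a fluid around a moving body as a principal bundle over the configurations of the body.
They assign to each velocity $\dot b$ of the body a fluid velocity $\sigma(\dot b)$ and write $u=\sigma(\dot b)+\xi$.
The section $\sigma$ is a connection, and $\xi$ obeys the vertical Lagrange-Poincar\'e equation.
We take for $\sigma$ the potential flow, which is the Neumann connection of \cite{LMMR86}; see also \cite{VKM09}.
In \cite{JV12} the curvature of $\sigma$ appears as a force on the body.
We use it instead to act on the fluid.
If the boundary moves quickly then $\xi$ is negligible, so the particles are displaced by the holonomy of $\sigma$.
The problem is thereby reduced to computing a holonomy group.

\subsection{Controllability and mixing}

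In section \ref{sec:hol} we introduce two stirring devices.
One is a small flexible patch on the wall of an arbitrary container with connected boundary.
The other is a rigid ball which translates near the center of a round container, and so has only $d$ degrees of freedom.
In both cases the amplitude of the motion is as small as we please.
Theorems \ref{thm:wall} and \ref{thm:ball} show that both holonomy groups are dense, for smooth convergence on compact subsets of the fluid domain.

We then deduce Theorem \ref{thm:main}, our converse to Kelvin's theorem.
From any smooth initial velocity, either device can approximate any volume-preserving isotopic rearrangement of the particles in an arbitrarily short time.
If $d=2$, or if the vorticity has compact support, the set of velocities reachable at any given time is dense in the coadjoint orbit.
In the latter case stirring can also keep the solution smooth forever.
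Finally, Theorem \ref{thm:mix} gives a motion of the ball, with all derivatives bounded, under which every mean-zero passive scalar $f_t$ satisfies
\begin{equation}\label{eq:mix}
\|f_t\|_{H^{-1}(F_t)}\le Ce^{-ct}\|f_0\|_{H^1(F_0)}.
\end{equation}

The controllability results for the Euler equations that we know rely on inflow or on a body force.
Coron \cite{Cor96} and Glass \cite{Gla00} proved exact controllability by letting fluid enter and leave the domain.
With the same kind of control, Glass and Horsin \cite{GH10,GH12} approximately prescribed the image of a curve or a surface.
The whole flow map has been controlled by body forces, for the Navier-Stokes equations on a torus, in \cite{Ner15}; see also \cite{KNRT25}.
For impermeable walls, \cite{VW08} gives an asymptotic description of slow deformations, and \cite{Boy12} obtains exponential stretching from rods which trace a pseudo-Anosov braid.
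In Stokes flow, the steering of a few passive particles by one active sphere is studied in \cite{WIGM21,SZAM24}.

Mixing by stirring has been studied since \cite{Are84}.
Exponential mixing is known for prescribed velocity fields \cite{ACM19,EZ19,BCZG23,NFS26}, for the stochastically forced Navier-Stokes equations \cite{BBPS22}, and for a randomized pair of point vortices \cite{Shi26}; see the survey \cite{CCIM23}.
We are not aware of an earlier smooth example which solves the Euler equations without a body force.

We borrow several tools.
Fast stirring is the scaling in Coron's return method \cite{Cor96}.
Section \ref{sec:wall} uses Runge approximation, as in \cite{GH10,GH12}, and Calder\'on's exponentials \cite{Cal80}.
The passage from a two-point Markov chain to mixing follows \cite{DKK04,BBPS22,BCZG23}.

\subsection{Conventions}

Throughout, $F\subset\R^d$ is a bounded connected open set with smooth boundary, and $\mu$ is the volume form.
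We write $G$ for the group of volume-preserving diffeomorphisms of $\Fb$ which are joined to the identity by a smooth path of such maps.
Its Lie algebra $\g$ consists of the smooth divergence-free fields on $\Fb$ tangent to $\partial F$.
We use the bracket $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$, which has the opposite sign to that of \cite{JV12}, and $e^{X}$ is the time-one map of $X$.
The one-form dual to $u$ is $u^\flat$, and $\Pj$ is the $L^2$-orthogonal projection of fields or one-forms onto $\g$.
We distinguish the topology $C^\infty(\Fb)$ from the topology $C^\infty_{\loc}$ of smooth convergence on compact subsets of $F$.
The space $H^{-1}$ is the dual of $H^1$.
The standard results that we quote are stated in Appendix \ref{app}.

\section{Stirring protocols and their holonomy}\label{sec:hol}

A \emph{protocol} on $[0,T]$ is a smooth path $\Theta_t$ of volume-preserving diffeomorphisms of $\R^d$, equal to the identity for $t$ near $0$ and $T$.
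The fluid domain is $F_t=\Theta_t(F)$.
A \emph{device} specifies $F$ and a class of admissible protocols.

\begin{example}[The flexible wall]\label{ex:wall}
Assume that $\partial F$ is connected.
Fix an open ball $U$ centered on $\partial F$, an integer $m_0$, and $\varepsilon_0>0$.
A protocol is admissible if $\Theta_t=\id$ outside $U$ and $\|\Theta_t-\id\|_{C^{m_0}}<\varepsilon_0$. \qedremark
\end{example}

\begin{example}[The rigid ball]\label{ex:ball}
Fix $0<\rho<R$ and $\varepsilon_0>0$ with $\rho+2\varepsilon_0<R$.
For $|b|<\varepsilon_0$ let
\[
F_b=\{x:|x|<R,\ |x-b|>\rho\},\qquad F=F_0.
\]
The admissible protocols are given by smooth loops $b(t)$ based at $0$.
To define $\Theta_t$, take the time-one map of a divergence-free field which depends linearly on $b(t)$, equals $b(t)$ on $\{|x|\le\rho+\varepsilon_0\}$, and is supported in $\{|x|<R\}$. \qedremark
\end{example}

Let $u$ be a smooth solution of \eqref{eq:euler} with $u(0)=u_0\in\g$, and let $\varphi_t:\Fb\to\Fb_t$ be its flow.
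The first equation in \eqref{eq:euler} says that $(\partial_t+\Lie_u)u^\flat$ is exact.
It is therefore equivalent to Kelvin's theorem, which states that $u^\flat-(\varphi_t)_*u_0^\flat$ is exact.
The path $\Theta_t^{-1}\circ\varphi_t$ shows that $\varphi_T\in G$.
Hence
\begin{equation}\label{eq:kelvin}
u(T)=\varphi_T\cdot u_0,\qquad\text{where}\quad \psi\cdot u_0:=\Pj(\psi_*u_0^\flat).
\end{equation}
This is the coadjoint action of $G$, and $u(T)$ lies on the orbit $G\cdot u_0$.

\subsection{The Neumann connection}

Put $\sigma_t=\nabla\Phi_t$, where $\Delta\Phi_t=0$ in $F_t$ and $\partial_n\Phi_t=V$ on $\partial F_t$.
This is the solution of \eqref{eq:euler} which starts from rest.
Its flow at time $T$ is the \emph{holonomy} of the protocol.
Since $\sigma$ is linear in $V$, the holonomy is unchanged by reparametrizing time.
In particular, we may use loops with corners by pausing at each corner.
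Concatenating and reversing protocols shows that the admissible holonomies form a subgroup $\Hol\subset G$.

Let $\h_0$ be the set of fields $\partial_sh_s|_{s=0}$, where $h_s$ is the holonomy of a smooth one-parameter family of admissible protocols and $h_0=\id$.
Let $\h$ be the closure of $\h_0$ in $C^\infty(\Fb)$.

Suppose that $b\mapsto F_b$ is a smooth family of domains, defined near $0\in\R^N$, whose small loops are admissible.
Let $\sigma_i(b)$ be the potential flow produced by the velocity $\dot b=e_i$.
The horizontal fields $E_i=\partial_{b_i}+\sigma_i$ are tangent to the boundary of $\{(b,x):x\in\Fb_b\}$.
The curvature and its covariant derivative are
\begin{align}
C_{ij}&:=[E_i,E_j]=\partial_{b_i}\sigma_j-\partial_{b_j}\sigma_i+[\sigma_i,\sigma_j],\label{eq:curv}\\
\nabla_kC_{ij}&:=[E_k,C_{ij}]=\partial_{b_k}C_{ij}+[\sigma_k,C_{ij}].\label{eq:dcurv}
\end{align}
Both are divergence free and tangent to $\partial F_b$.
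The first two terms in \eqref{eq:curv} are gradients, so that $C_{ij}=\Pj[\sigma_i,\sigma_j]$ at $b=0$.

The next proposition is the easy half of the Ambrose-Singer theorem \cite{AS53}.

\begin{prop}\label{prop:AS}
The set $\h_0$ is a vector space, and $\h$ is a closed Lie subalgebra of $\g$ which contains $C_{ij}(0)$ and $\nabla_kC_{ij}(0)$.
For $X\in\h$, the map $e^X$ lies in the closure of $\Hol$ in $C^\infty(\Fb)$.
\end{prop}

\begin{proof}
Concatenating families and rescaling $s$ shows that $\h_0$ is a vector space.
Conjugating them shows that $\h_0$ is invariant under push-forward by $\Hol$.
If $X=\partial_sh_s|_{s=0}$ and $Y\in\h_0$, then $[X,Y]=-\partial_s(h_s)_*Y|_{s=0}$ lies in $\h$.
By continuity $\h$ is a Lie algebra.

The map $(h_{1/n})^n$ is the time-one map of a time-dependent field which repeats $n$ times the velocity field of $h_s$, $0\le s\le1/n$.
This field tends to $X$ in every $C^m(\Fb)$, uniformly in time, so $(h_{1/n})^n\to e^X$.
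The case $X\in\h$ follows from the continuous dependence of flows.

Let $\tau_\epsilon$ be parallel transport from $0$ to $\epsilon e_k$ along a segment.
Let $h(s,t)$ be the holonomy of the loop which follows this segment, goes around the rectangle with sides $se_i$ and $te_j$, and returns.
Then $h(s,0)=h(0,t)=\id$ and $\partial_t\partial_sh(0,0)=\pm\tau_\epsilon^*C_{ij}(\epsilon e_k)$.
Since $\partial_sh(0,t)\in\h_0$, we find that $\tau_\epsilon^*C_{ij}(\epsilon e_k)\in\h$.
At $\epsilon=0$, the value of this field is $C_{ij}(0)$ and its derivative is $\nabla_kC_{ij}(0)$.
\end{proof}

\subsection{From the algebra to the group}

Let $\s\subset\g$ consist of the fields $X$ with $i_X\mu=d\beta$, where $\beta$ is a $(d-2)$-form with compact support in $F$.
When $d=2$ we also require $\int_F\beta\,\mu=0$.

\begin{lem}\label{lem:exact}
For every $X\in\g$ the form $i_X\mu$ is exact, and $\s$ is $C^\infty_{\loc}$-dense in $\g$.
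\end{lem}

\begin{proof}
The closed form $i_X\mu$ has zero integral over each component of $\partial F$, and these components generate $H_{d-1}(\Fb;\R)$.
So $i_X\mu=d\beta$.
Cut $\beta$ off outside a given compact set.
If $d=2$, correct its integral by a bump function supported outside that set.
\end{proof}

The first part of the following proposition is standard in control theory; compare \cite[Theorem 1]{AK26}.

\begin{prop}\label{prop:group}
Suppose that $\h$ is $C^\infty_{\loc}$-dense in $\g$.
\begin{enumerate}
\item The group $\Hol$ is $C^\infty_{\loc}$-dense in $G$.
\item The group $\Hol$ acts transitively on the space $F^{(N)}$ of $N$-tuples of distinct points of $F$.
For each $\mathbf x\in F^{(N)}$ there is a smooth family of admissible protocols, with holonomies $h_s$ for $s$ near $0\in\R^{Nd}$, such that $h_0=\id$ and $s\mapsto h_s\mathbf x$ is a local diffeomorphism.
\end{enumerate}
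\end{prop}

\begin{proof}
Let $\psi\in G$ be the time-one map of $X_t\in\g$, and let $K\subset F$ be compact.
The trajectories starting in $K$ stay in the interior of a compact set $K'\subset F$.
Approximate $X_t$ in $C^{m+1}(K')$, uniformly in $t$, by a piecewise constant path in $\h$.
Its time-one map is close to $\psi$ in $C^m(K)$, and it lies in the closure of $\Hol$ by Proposition \ref{prop:AS}.

For (2), evaluation at $\mathbf x$ maps $\g$ onto $\R^{Nd}$.
By density it also maps the subspace $\h_0$ onto $\R^{Nd}$.
Concatenating $Nd$ one-parameter families gives $h_s$.
All orbits are therefore open, and $F^{(N)}$ is connected.
\end{proof}

\section{The holonomy of a flexible wall}\label{sec:wall}

For a flexible wall, the curvature at the reference shape already spans a dense subspace.

\begin{thm}\label{thm:wall}
For the device of Example \ref{ex:wall}, $\h$ is $C^\infty_{\loc}$-dense in $\g$.
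\end{thm}

\begin{proof}
Choose a coordinate disc $\Gamma\subset\partial F$ with closure in $U$.
Let $\mathcal D$ be the space of $f\in C_c^\infty(\Gamma)$ with mean zero, and let $\Phi_f$ be a harmonic function with $\partial_n\Phi_f=f$.
By the Poincar\'e lemma with compact supports, $f\,dS=d\beta$ for a $(d-2)$-form $\beta$ with compact support in $\Gamma$.
Extend $\beta$ to a form with compact support in $U$, and define $Z_f$ by $i_{Z_f}\mu=d\beta$.
Then $Z_f$ is divergence free and $Z_f\cdot n=f$.
Applying Proposition \ref{prop:AS} to $F_b=e^{b_1Z_f}e^{b_2Z_g}(F)$, we obtain
\[
\Pj[\nabla\Phi_f,\nabla\Phi_g]\in\h\qquad\text{for all }f,g\in\mathcal D.
\]

Let $\alpha$ be a distributional one-form with compact support in $F$ which annihilates these fields, and put $\omega=d\alpha$.
We will show that $\omega=0$.
By Lemma \ref{lem:exact}, $\alpha$ then annihilates $\g$, and the Hahn-Banach theorem finishes the proof.

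\step{1}
Solve $\Delta p=\dv\alpha$ with $\partial_np=0$, and set $v=\alpha-dp$.
Then $v$ is divergence free, smooth near $\partial F$ and tangent to it.
Moreover $dv=\omega$, and $\langle\alpha,\Pj Y\rangle=\langle v,Y\rangle$ for every smooth field $Y$ on $\Fb$.
Now integrate the identity
\[
v([X,Y])=X(v(Y))-Y(v(X))-\omega(X,Y)
\]
over $F$, with $X=\nabla\Phi_f$ and $Y=\nabla\Phi_g$.
This gives
\begin{equation}\label{eq:green}
\int_\Gamma\big(f\,v\cdot\nabla\Phi_g-g\,v\cdot\nabla\Phi_f\big)\,dS=\int_F\omega(\nabla\Phi_f,\nabla\Phi_g),
\end{equation}
where the right side is a distributional pairing.
By bilinearity we may allow $f$ and $g$ to be complex.

\step{2}
We show that $v=0$ on $\Gamma$.
As $v$ is tangential, \ref{app:DN} shows that $g\mapsto v\cdot\nabla\Phi_g|_{\partial F}$ is a pseudodifferential operator of order zero with principal symbol $i\,v\cdot\xi/|\xi|$.
Let $\chi\in C_c^\infty(\Gamma)$ be real, and let $\theta$ be a nonzero linear function of the coordinates on $\Gamma$.
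Take $g=\chi e^{i\lambda\theta}$, corrected to have mean zero by an $O(\lambda^{-\infty})$ multiple of a fixed bump function, and take $f=\bar g$.
As $\lambda\to\infty$, the left side of \eqref{eq:green} tends to
\[
2i\int_\Gamma\chi^2\,\frac{v\cdot\nabla\theta}{|\nabla\theta|}\,dS.
\]
The right side tends to zero, since $g\rightharpoonup0$ and so $\nabla\Phi_g\to0$ in $C^\infty_{\loc}$.
As $\chi$ and $\theta$ are arbitrary, $v=0$ on $\Gamma$.
Thus the right side of \eqref{eq:green} vanishes for all $f,g\in\mathcal D$.

\step{3}
Let $w$ be a distributional vector field with compact support in $F$, and suppose that $\langle w,\nabla\Phi_f\rangle=0$ for all $f\in\mathcal D$.
We claim that $\langle w,\nabla\phi\rangle=0$ for every harmonic function $\phi$ on $\R^d$.
Solve $\Delta q=\dv w$ with $\partial_nq=0$.
For $\phi$ smooth on $\Fb$ and harmonic, Green's formula gives
\[
\langle w,\nabla\phi\rangle=\int_{\partial F}q\,\partial_n\phi\,dS.
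\]
Taking $\phi=\Phi_f$ shows that $q$ is constant on $\Gamma$.
Now $q$ is harmonic in a collar of $\partial F$, and this collar is connected.
Uniqueness for the Cauchy problem implies that $q$ is constant there, and the claim follows.

Applying the claim to each argument of $\omega$ in turn, we find that $\int_F\omega(\nabla\phi,\nabla\phi')=0$ for all harmonic $\phi,\phi'$ on $\R^d$.

\step{4}
Let $k,\eta\in\R^d$ be orthogonal vectors of equal length.
The functions $\phi=e^{(\eta-ik)\cdot x/2}$ and $\phi'=e^{(-\eta-ik)\cdot x/2}$ are harmonic.
Since $\hat\omega(k)=ik\wedge\hat\alpha(k)$, Step 3 yields
\[
0=-\tfrac i2\,\hat\omega(k)(\eta,k)=-\tfrac12|k|^2\,\hat\alpha(k)\cdot\eta.
\]
Hence $\hat\alpha(k)$ is parallel to $k$ for every $k\neq0$, and $\omega=0$.
\end{proof}

\section{The holonomy of a rigid ball}\label{sec:ball}

For a rigid ball the base has finite dimension, and we must take infinitely many brackets.
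We use the coordinates $z=r^d/d\in[z_0,z_1]$ and $\theta=x/r\in S^{d-1}$, where $r=|x|$, so that $\mu=dz\wedge dS$.
Let $\ell_i=x_i/r$, and let $\nabla_S$ and $\Delta_S$ be the gradient and Laplacian of the unit sphere.
Then
\[
\Delta_S\ell_i=-(d-1)\ell_i,\qquad \sum_i\ell_i^2=1,\qquad \sum_i|\nabla_S\ell_i|^2=d-1.
\]
For $g\in C^\infty[z_0,z_1]$ define the divergence-free fields
\begin{equation}\label{eq:Z}
Z_i[g]=g(z)\,\ell_i\,\partial_z+\frac{g'(z)}{d-1}\,\nabla_S\ell_i,\qquad i=1,\dots,d.
\end{equation}

Call a family of fields $Y_1,\dots,Y_d$ \emph{equivariant} if the linear map $e_i\mapsto Y_i$ commutes with the action of $O(d)$.
Considering the stabilizer of a point shows that such a family has the form $g(z)\ell_i\partial_z+\tilde g(z)\nabla_S\ell_i$.
If it is divergence free, it therefore equals $Z_i[g]$.
In particular, it is determined by its radial components.

\begin{thm}\label{thm:ball}
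For the device of Example \ref{ex:ball}, $\h$ contains $\s$, as well as $Z_i[g]$ for every $g$ which vanishes at $z_0$ and $z_1$.
In particular, $\h$ is $C^\infty_{\loc}$-dense in $\g$.
\end{thm}

\begin{proof}
The argument has several stages, which we list first.

\medskip\noindent{\bf Roadmap:}
\begin{enumerate}
\item[\bf 1.] We compute the curvature at $b=0$, which is a differential rotation.
\item[\bf 2.] We show that its covariant divergence has the form $Z_i[g_0]$.
\item[\bf 3.] We show that $g_0$ vanishes only at $z_0$ and $z_1$, and simply.
\item[\bf 4.] We obtain all the fields $Z_i[g]$ by Weierstrass approximation.
\item[\bf 5.] We obtain $\s$ by duality.
\end{enumerate}

\step{1}
We write $\partial_j$ for $\partial/\partial x_j$, and put
\[
w_i=x_ir^{-d},\qquad D_i=\nabla w_i,\qquad Q_{ij}=x_ix_j-\delta_{ij}r^2/d,
\]
so that $\partial_jw_i=-d\,Q_{ij}r^{-d-2}$.
With $\kappa=\rho/R$, define
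\[
a=\frac{-\kappa^d}{1-\kappa^d},\qquad c=\frac{-\rho^d}{(d-1)(1-\kappa^d)},\qquad \nu=\frac1{1-\kappa^{d+2}},\qquad a'=\frac{d^2\nu c}{2R^{d+2}}.
\]
The potential of $\sigma_i(b)$ is
\[
ax_i+c\,w_i(x-b)+\sum_jb_jQ_{ij}(x)\big(a'+d(\nu-1)c\,r^{-d-2}\big)+O(|b|^2).
\]
Indeed, each displayed term is harmonic.
On the moving sphere the first two terms satisfy the boundary condition exactly, and the third has zero radial derivative at $r=\rho$.
On the outer sphere, the part of order zero is $ax_i+cw_i$ and the part of order one is $\sum_jb_jQ_{ij}(a'+d\nu c\,r^{-d-2})$.
Both have zero radial derivative at $r=R$.

Thus at $b=0$, writing $s=(\rho/r)^d$, we have
\begin{equation}\label{eq:sigma}
\sigma_i=ae_i+cD_i,\qquad x\cdot\sigma_i=x_i\,\frac{s-\kappa^d}{1-\kappa^d},\qquad \partial_{b_j}\sigma_i=a'\nabla Q_{ij}-\nu c\,\partial_jD_i.
\end{equation}
The last expression is symmetric and trace free in $i,j$.

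From $D_i=r^{-d}(e_i-d\,x_ix/r^2)$ we find that $D_i\cdot\nabla D_j$ equals $d\,r^{-2d-2}\big((d-1)x_ie_j-x_je_i\big)$ plus terms symmetric in $i,j$.
Also $[e_i,D_j]+[D_i,e_j]=\partial_iD_j-\partial_jD_i=0$.
So \eqref{eq:curv} gives
\begin{equation}\label{eq:T}
C_{ij}(0)=c^2T_{ij},\qquad T_{ij}:=[D_i,D_j]=d^2r^{-2d-2}(x_ie_j-x_je_i).
\end{equation}
In particular $T_{ij}\in\h$.
Note that $x\cdot T_{ij}=0$ and
\begin{equation}\label{eq:trace}
\sum_je_j\cdot T_{ij}=d^2(d-1)\,r^{-2d-2}x_i.
\end{equation}

\step{2}
The fields $Y_i=\sum_j\nabla_jC_{ij}(0)$ lie in $\h$ and form an equivariant family.
Since $\sum_j\partial_{b_j}\sigma_j=0$ at $b=0$, equations \eqref{eq:curv} and \eqref{eq:dcurv} give
\[
Y_i=\sum_j\partial_{b_j}(\partial_{b_i}\sigma_j-\partial_{b_j}\sigma_i)+\sum_j[\partial_{b_j}\sigma_i,\sigma_j]+\sum_j[\sigma_j,C_{ij}].
\]
We compute $x\cdot Y_i$ modulo linear combinations of $x_i$ and $x_ir^{-d}$.

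The first sum is the gradient of an equivariant family of harmonic functions.
These are combinations of $x_i$ and $w_i$, so the first sum contributes nothing.

Expand the second sum using \eqref{eq:sigma}.
The terms containing $a'$ are equivariant and homogeneous of degree $0$ or $-d$, so they too contribute nothing.
Next, $\sum_j[\partial_jD_i,e_j]=-\Delta D_i=0$.
Since $\sum_j\partial_jD_j=0$, what remains is
\[
-\nu c^2\sum_j[\partial_jD_i,D_j]=-\nu c^2\sum_j\partial_jT_{ij}.
\]
As $x\cdot\partial_jT_{ij}=-e_j\cdot T_{ij}$, equation \eqref{eq:trace} shows that this contributes $\nu c^2d^2(d-1)r^{-2d-2}x_i$.

For the third sum we use $x\cdot[X,Y]=X(x\cdot Y)-Y(x\cdot X)$.
By \eqref{eq:sigma}--\eqref{eq:trace} it contributes
\[
-c^2\sum_jT_{ij}(x\cdot\sigma_j)=-c^2d^2(d-1)\,r^{-2d-2}x_i\,\frac{s-\kappa^d}{1-\kappa^d}.
\]

Put $s_0=\kappa^d$, $p=2+2/d$ and $q=\nu(1-s_0)$.
Adding the contributions, we obtain
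\[
x\cdot Y_i=c_*x_i\,\big(k(s)-L(s)\big),\qquad k(s)=s^p(q+s_0-s),
\]
where $c_*>0$ and $L$ is affine.
Since $Y_i$ is tangent to both spheres, $L$ is the chord of $k$ over $[s_0,1]$.
Hence $Y_i=Z_i[g_0]$ with $g_0=c_*r^{d-1}(k-L)(s)$.

\step{3}
On $s>0$, the function $k''$ changes sign once, from positive to negative, at $s=(q+s_0)(p-1)/(p+1)$.
This point is less than $1$, because $q+s_0<2$ and $p\le3$.

We have $k(s_0)=q\kappa^{2d+2}$ and $k(1)=q\kappa^{d+2}$, so $L$ has slope $q\kappa^{d+2}$.
Therefore
\[
(k-L)'(s_0)=\kappa^{d+2}\big((p-1)q-\kappa^d\big).
\]
This is positive, since
\[
(p-1)q=\frac{(d+2)(1-\kappa^d)}{d(1-\kappa^{d+2})}=\frac{\int_\kappa^1t^{d-1}\,dt}{\int_\kappa^1t^{d+1}\,dt}>1.
\]
So $k-L$ leaves zero with positive slope, is convex on a possibly empty initial interval, and is then strictly concave until it vanishes at $s=1$.
It is therefore positive on $(s_0,1)$, and its zeros at the two endpoints are simple.

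\step{4}
Let $\mathcal P$ be the closed subspace of those $g\in C^\infty[z_0,z_1]$ for which all $Z_i[g]$ lie in $\h$.
For $g\in\mathcal P$, the fields $\sum_j[T_{ij},Z_j[g]]$ lie in $\h$ and form an equivariant family.
By \eqref{eq:trace}, their $\partial_z$-components are
\[
\sum_jT_{ij}(g\ell_j)=d^2(d-1)\,r^{-2d-2}g\,\ell_i.
\]
Thus $\mathcal P$ is stable under multiplication by $r^{-2d-2}$.
This function has nonvanishing derivative, so polynomials in it are dense in $C^\infty[z_0,z_1]$.
Hence $\mathcal P\supset g_0\,C^\infty[z_0,z_1]$.
By Step 3, $\mathcal P$ contains every $g$ which vanishes at the endpoints.

\step{5}
Let $\h_c$ consist of the elements of $\h$ with compact support in $F$.
Let $\mathcal A$ be the space of distributional one-forms on $F$ which annihilate $\h_c$.
A continuous functional on $C^\infty(\Fb;\R^d)$ which vanishes on $\h$ restricts to an element of $\mathcal A$.
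By the Hahn-Banach theorem, it suffices to show that $\mathcal A$ annihilates $\s$.

Write $Y\in\h_c$ as $y\,\partial_z+W$, with $W$ tangent to the spheres.
Choose $g\in C_c^\infty(z_0,z_1)$ equal to $1$ near the support of $Y$.
Then $[Z_i[g],Y]\in\h_c$ has tangential part $\ell_i\partial_zW$.
Iterating this operation on the fields \eqref{eq:Z}, we find that $\h_c$ contains a field with tangential part
\[
g^{(n+1)}(z)\,M(\theta)\nabla_S\ell_j
\]
for every $g\in C_c^\infty(z_0,z_1)$ and every monomial $M$ of degree $n$ in the $\ell_i$.
The fields $M\nabla_S\ell_j$ span a dense subspace of the vector fields on $S^{d-1}$.

Let $\alpha\in\mathcal A$.
Subtracting the differential of a $z$-primitive of $\alpha(\partial_z)$, we may assume that $\alpha(\partial_z)=0$.
This changes neither $d\alpha$ nor the pairing with $\h_c$.
For $W=M\nabla_S\ell_j$, the distribution $z\mapsto\int_{S^{d-1}}\alpha(W)$ is then killed by $\partial_z^{n+1}$.
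So it is a polynomial, and so is its derivative $\int_{S^{d-1}}d\alpha(\partial_z,W)$.
If $d\alpha$ has compact support, all these derivatives vanish.
Then $i_{\partial_z}d\alpha=0$, so $d\alpha$ is independent of $z$, and hence $d\alpha=0$.

Now let $\alpha\in\mathcal A$ be arbitrary and put $\omega=d\alpha$.
For $g\in C_c^\infty(z_0,z_1)$, the form $\Lie_{Z_i[g]}\alpha$ lies in $\mathcal A$ and has compact support.
The previous paragraph gives $\Lie_{Z_i[g]}\omega=0$.
This condition is local, so it holds for all smooth $g$.
Taking $g=1$ yields
\[
\ell_i\,\Lie_{\partial_z}\omega+d\ell_i\wedge i_{\partial_z}\omega=0.
\]
Multiplying by $\ell_i$ and summing gives $\Lie_{\partial_z}\omega=0$.
Consequently $d\ell_i\wedge i_{\partial_z}\omega=0$ for all $i$.

If $d\ge3$, this forces $i_{\partial_z}\omega=0$, so $\omega$ is a two-form on the sphere.
Taking $g=z$ shows that $\omega$ is invariant under each $\nabla_S\ell_i$.
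The brackets of these fields generate the rotations, so $\omega$ is rotation invariant and therefore smooth.
At the point $e_i$, the field $\nabla_S\ell_i$ vanishes and has derivative $-\mathrm{Id}$, so that $\Lie_{\nabla_S\ell_i}\omega=-2\omega$ there.
Hence $\omega=0$.

If $d=2$, then $\omega=f(\theta)\mu$, and taking $g=z$ shows that $f$ is constant.
In either case, for $X\in\s$ with $i_X\mu=d\beta$ we get $\langle\alpha,X\rangle=\pm\int_F\omega\wedge\beta=0$.
So $\s\subset\h$, and the last assertion follows from Lemma \ref{lem:exact}.
\end{proof}

\section{A converse to Kelvin's theorem}\label{sec:euler}

We now return to flows with vorticity.
The vertical part $\xi=u-\sigma$ has a negligible effect when a protocol is run quickly.

\begin{prop}\label{prop:fast}
Let $\Theta_t$ be a protocol on $[0,1]$ with holonomy $h$, and let $u_0\in\g$.
There is $\delta_0>0$, depending only on $\Theta$ and an upper bound for $\|u_0\|_{C^4}$, such that for $\delta<\delta_0$ the system \eqref{eq:euler} in $F_{t/\delta}$ has a smooth solution on $[0,\delta]$ starting from $u_0$.
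As $\delta\to0$, its final flow map tends to $h$ in $C^\infty(\Fb)$, uniformly for $u_0$ in bounded subsets of $C^\infty(\Fb)$.
\end{prop}

\begin{proof}
Replacing $u(t)$ by $\delta u(\delta t)$, we must solve \eqref{eq:euler} in $F_t$, $0\le t\le1$, with datum $\delta u_0$.
Write the solution as $\sigma+\xi$, and let $\Pj_t$ be the projection $\Pj$ on $F_t$.
By Kelvin's form of the equations, we need a fixed point of
\[
(\Lambda\xi)_t=\delta\,\Pj_t\big((\varphi_t)_*u_0^\flat\big),\qquad \varphi_t\text{ the flow of }\sigma+\xi.
\]
This is the integrated form of the vertical equation of \cite{JV12}.

Fix $\gamma\in(0,1)$ and write $\|\cdot\|_j$ for the $C^{j,\gamma}(\Fb_t)$ norm.
Consider the divergence-free fields $\xi_t$ tangent to $\partial F_t$ which satisfy $\|\xi_t\|_3\le1$ and are continuous in $t$ for $\|\cdot\|_1$ after pull-back by $\Theta_t$.
They form a complete metric space for the distance $\sup_t\|\xi_t-\xi_t'\|_1$.
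On this space the maps $\varphi_t^{\pm1}$ are bounded in $C^{3,\gamma}$, and they depend on $\xi$ in a Lipschitz way in $C^{1,\gamma}$.
Since $d\big((\varphi_t)_*u_0^\flat\big)=(\varphi_t)_*du_0^\flat$, the estimate \ref{app:divcurl} gives
\[
\|(\Lambda\xi)_t\|_3\le C\delta,\qquad \|(\Lambda\xi-\Lambda\xi')_t\|_1\le C\delta\sup_{t'}\|\xi_{t'}-\xi'_{t'}\|_1.
\]
So $\Lambda$ is a contraction for small $\delta$.

For each $j$, the usual tame estimates for flows and compositions give
\[
\|(\Lambda\xi)_t\|_j\le\delta C_j\Big(1+\int_0^t\|\xi_{t'}\|_j\,dt'\Big).
\]
Taking $\delta\le1$, the iterates $\Lambda^n0$ thus satisfy $\|(\Lambda^n0)_t\|_j\le\delta C_je^{C_jt}$.
The fixed point is therefore $O(\delta)$ in every $C^j$, and it is smooth in time by the equation.
Hence the flow of $\sigma+\xi$ converges to that of $\sigma$.
\end{proof}

\begin{thm}\label{thm:main}
Consider the device of Example \ref{ex:wall} or Example \ref{ex:ball}.
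Let $u_0\in\g$ and $\psi\in G$, let $K\subset F$ be compact, and let $m\in\mathbb N$, $2<p<\infty$ and $\varepsilon>0$.
For every sufficiently small $T>0$ there is an admissible protocol on $[0,T]$ for which \eqref{eq:euler} has a smooth solution, starting from $u_0$, with the following properties.
\begin{enumerate}
\item The flow satisfies $\|\varphi_T-\psi\|_{C^m(K)}<\varepsilon$.
\item If $du_0^\flat$ has compact support in $F$, then $\|u(T)-\psi\cdot u_0\|_{C^m(\Fb)}<\varepsilon$.
\item If $d=2$, then $\|u(T)-\psi\cdot u_0\|_{W^{1,p}(F)}<\varepsilon$.
\end{enumerate}
Under the hypothesis of (2) or (3), the same is true for every $T>0$.
\end{thm}

\begin{proof}
By Theorems \ref{thm:wall} and \ref{thm:ball} and Proposition \ref{prop:group}, there are $h_n\in\Hol$ with $h_n\to\psi$ in $C^\infty_{\loc}$.
By the inverse function theorem, also $h_n^{-1}\to\psi^{-1}$ in $C^\infty_{\loc}$.
The field $h_n\cdot u_0-\psi\cdot u_0$ has vorticity $(h_n)_*du_0^\flat-\psi_*du_0^\flat$.
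In case (2) this tends to zero in $C^\infty(\Fb)$.
In case (3) it is bounded and tends to zero pointwise, and hence in $L^p$.
The circulation of the field around any closed curve in $F$ also tends to zero, since $\Pj$ does not change circulations.
By \ref{app:divcurl}, $h_n\cdot u_0\to\psi\cdot u_0$ in the stated norms.
Fix a large $n$ and run the protocol of $h_n$ in a short time $T$.
Proposition \ref{prop:fast} and \eqref{eq:kelvin} then give (1)--(3).

Now let $T$ be arbitrary.
Suppose first that the solution in the fixed domain $F$ is smooth on $[0,T]$, with flow $\chi_t$.
This always holds when $d=2$ \cite{Kat67}.
Choose $h_n\in\Hol$ with $h_n\circ\chi_T\to\psi$ in $C^\infty_{\loc}$.
Wait until time $T-\delta$, and then run the protocol of $h_n$ in time $\delta$.
By the uniformity in Proposition \ref{prop:fast}, $\varphi_T\to h_n\circ\chi_T$ as $\delta\to0$, and we conclude as before.

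It remains to treat case (2) in general.
Applying Proposition \ref{prop:fast} to the constant protocol gives a lifespan $\tau>0$ valid for all data in the $C^4$ unit ball around $u_0$.
Suppose that the present state lies in this ball and that more than $\tau$ units of time remain.
Wait for a time $\tau/2$.
The state is now $\chi\cdot u_0$ for some $\chi\in G$, and its vorticity still has compact support.
Using the short-time statement with target $\chi^{-1}$, we return to the ball in less than $\tau/2$.
After finitely many such cycles, the remaining time is positive and at most $\tau$.
We finish as in the previous paragraph, with target $\psi$ composed with the inverse of the accumulated flow map.
\end{proof}

\begin{cor}\label{cor:orbit}
For either device and any $T>0$, the set of velocities reachable from $u_0$ at time $T$ is a dense subset of $G\cdot u_0$.
Density holds in $W^{1,p}(F)$ for all $p<\infty$ if $d=2$, and in $C^\infty(\Fb)$ if the vorticity has compact support.
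In the latter case, some infinite concatenation of admissible protocols gives a smooth solution for all $t\ge0$.
\end{cor}

\begin{proof}
Combine \eqref{eq:kelvin} with Theorem \ref{thm:main}.
For the last assertion, repeat the cycles in its proof indefinitely.
\end{proof}

\begin{remark}
In these cases, the infimum and supremum of the energies obtainable by operating on the boundary are those of the whole orbit.
This is the principle on which Kelvin's discussion \cite{Tho80} rests. \qedremark
\end{remark}

\section{Exponential mixing in the irrotational regime}\label{sec:mix}

So far we have allowed the boundary to move arbitrarily fast.
We now bound its speed, and show that the ball still mixes at an exponential rate.

\begin{thm}\label{thm:mix}
For the device of Example \ref{ex:ball} there is a smooth path $b:[0,\infty)\to\{|b|<\varepsilon_0\}$, with all derivatives bounded, which has the following property.
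The solution of \eqref{eq:euler} starting from rest is bounded in every $C^m(\Fb_t)$, uniformly in $t$.
There are $C,c>0$ such that \eqref{eq:mix} holds with $f_t=f_0\circ\varphi_t^{-1}$, for all $t\ge0$ and all $f_0\in H^1(F)$ of mean zero.
\end{thm}

\begin{proof}
We concatenate independent random loops of duration one, drawn from a compact smooth family.
The bounds on $b$ and on the velocity are then automatic.

\medskip\noindent{\bf Roadmap:}
\begin{enumerate}
\item[\bf 1.] We find a random map which repels particles from the walls.
\item[\bf 2.] We find a random map which stretches in the interior.
\item[\bf 3.] We combine them and replace them by true holonomies.
\item[\bf 4.] We construct a Lyapunov function for pairs of particles.
\item[\bf 5.] We apply Harris' theorem.
\item[\bf 6.] We deduce \eqref{eq:mix} for almost every sequence of loops.
\end{enumerate}

\step{1}
Let $\zeta=(z-z_0)(z_1-z)$ and $\lambda=-\log(\zeta/\max\zeta)\ge0$.
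For $h\in G$, the function $\lambda\circ h-\lambda$ extends continuously to $\Fb$.
In the supremum norm it depends continuously on $h\in C^1(\Fb)$.

The fields $Z_i=Z_i[\zeta]$ lie in $\h$ by Theorem \ref{thm:ball}.
The functions $Z_i\lambda=-\zeta'\ell_i$ are smooth on $\Fb$, and
\[
\sum_iZ_i(Z_i\lambda)=2\zeta-(\zeta')^2,
\]
which is negative on $\partial F$.
Let $h_1$ be chosen uniformly from the $2d$ maps $e^{\pm tZ_i}$, where $t$ is small and fixed.
By Taylor's formula there are $c_0>0$ and a compact set $K\subset F$ such that
\[
\E[\lambda(h_1x)-\lambda(x)]\le-4c_0\qquad\text{for }x\in F\setminus K.
\]
Let $C_1$ be an upper bound for $|\lambda\circ h_1-\lambda|$ and for $\big|\log|Dh_1(x)w|\big|$, $|w|=1$.

\step{2}
Choose $\eta>0$ so that each ball of radius $2\eta$ centered in $K$ has closure in $F$, and $\lambda$ oscillates by at most $c_0$ on it.
Let $\Xi\in C_c^\infty(0,\eta^2)$ be nonzero with integral zero, and put $\chi=\Xi'$.
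For an antisymmetric matrix $A$ and a point $x_0$ within $\eta$ of $K$, consider
\[
X(x)=\chi(|y|^2)Ay=\tfrac12A\nabla\big(\Xi(|y|^2)\big),\qquad y=x-x_0.
\]
This field belongs to $\s$, and hence to $\h$.
Its flow is $x\mapsto x_0+\exp(\tau\chi(|y|^2)A)y$, so
\[
|De^{\tau X}(x)w|=|w+\tau w'|,\qquad w'=2\chi'(|y|^2)(y\cdot w)Ay.
\]
For each $x\in K$ and each unit vector $w$, we can choose $x_0$ and $A$ with $w'\neq0$.
By compactness, there are fields $X_1,\dots,X_J$ of this form and $c_1>0$ such that $\max_j|w_j'|\ge c_1$ for all such $(x,w)$.

If $s$ is uniform on $[-1,1]$, then for all vectors $w,w'$ we have
\[
\E\log|w+sw'|\ge\log\max(|w|,|w'|)-C_0
\]
with an absolute constant $C_0$.
To see this, project onto the longer vector and use the local integrability of the logarithm.

Let $h_2=e^{\tau X_j}$, with $j$ uniform in $\{1,\dots,J\}$ and $\tau$ uniform in $[-L,L]$.
Then $|\lambda\circ h_2-\lambda|\le c_0$, and for unit vectors $w$,
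\[
\E\log|Dh_2(x)w|\ge
\begin{cases}
-C_0,&x\in F,\\
J^{-1}\log(c_1L)-C_0,&x\in K.
\end{cases}
\]

\step{3}
Let $h$ be $h_1$ or $h_2$, each with probability $1/2$.
Outside $K$ we have
\[
\E[\lambda(hx)-\lambda(x)]\le-\tfrac32c_0,\qquad \E\log|Dh(x)w|\ge-\tfrac12(C_0+C_1).
\]
Choose $B>0$ with $\frac32Bc_0\ge\frac12(C_0+C_1)+2$.
Then choose $L$ so large that $\E\log|Dh(x)w|\ge\frac12B(C_1+c_0)+2$ on $K$.

Now replace the law of $\tau$ by a fine finite grid.
Using Proposition \ref{prop:AS}, replace each of the resulting finitely many maps by an element of $\Hol$ which is close to it in $C^1(\Fb)$.
We obtain a random $h\in\Hol$, taking finitely many values, with
\begin{align}
\E[\lambda(hx)-\lambda(x)]&\le-c_0&&\text{for }x\in F\setminus K,\label{eq:d1}\\
\E\big[B(\lambda(hx)-\lambda(x))-\log|Dh(x)w|\big]&\le-1&&\text{for }x\in F,\ |w|=1.\label{eq:d2}
\end{align}

\step{4}
The random variables in \eqref{eq:d1} and \eqref{eq:d2} are uniformly bounded, and $e^s\le1+s+s^2$ for $|s|\le1$.
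So for a small $a>0$, with $a<1$ and $aB<1$, the function $W=e^{aB\lambda}$ satisfies
\[
\E\,W(hx)\le\gamma W(x)+b_0,\qquad \E\big[W(hx)\,|Dh(x)w|^{-a}\big]\le\gamma^2W(x)
\]
for some $\gamma<1$ and $b_0>0$.

The maps $h$ are smooth on $\Fb$.
Hence $|hx-hy|/|Dh(x)(x-y)|\to1$ uniformly as $|x-y|\to0$.
Treating nearby and distant pairs separately, we get
\[
\E\big[W(hx)\,|hx-hy|^{-a}\big]\le\gamma W(x)|x-y|^{-a}+C_2W(x)
\]
for all $(x,y)\in F^{(2)}$.
Take $A_0$ so large that $\gamma_1:=\gamma+C_2/A_0<1$, and define
\[
\mathcal V(x,y)=W(x)|x-y|^{-a}+A_0\big(W(x)+W(y)\big).
\]
Then $\E\,\mathcal V(hx,hy)\le\gamma_1\mathcal V(x,y)+b_1$, where $b_1=2A_0b_0$.
The function $\mathcal V$ is integrable on $F\times F$, and its sublevel sets are compact in $F^{(2)}$.

\step{5}
Fix $\gamma_2\in(\gamma_1,1)$ and $R_0>2b_1/(1-\gamma_2)$, and let $S=\{\mathcal V\le R_0\}$.
Take a pair $\mathbf x_0\in F^{(2)}$ and the family $h_s$ of Proposition \ref{prop:group}(2), with $s$ uniform in a small closed ball.
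By the inverse function theorem, $\mathbf x_0$ has neighborhoods $O$ and $O'$ with the following property.
For all $\mathbf x\in O$, the law of $h_s\mathbf x$ dominates a fixed multiple of Lebesgue measure on $O'$.
By transitivity and compactness, there are $k_1,\dots,k_I\in\Hol$ such that every pair in $S$ is sent into $O$ by some $k_i$.
Let $h'=h_s\circ k_i$, with $i$ uniform.

We have $\mathcal V(h'x,h'y)\le C_3\mathcal V(x,y)$ for some $C_3$.
Our final random holonomy is $h'$ with probability $\epsilon$ and $h$ otherwise, where $\epsilon>0$ satisfies $(1-\epsilon)\gamma_1+\epsilon C_3\le\gamma_2$.
Let $P$ be the transition operator of the resulting chain on $F^{(2)}$.
Then $P\mathcal V\le\gamma_2\mathcal V+b_1$, and the transition probabilities from $S$ have a common nonzero minorant.
Normalized Lebesgue measure is invariant.
By \ref{app:harris} there is $\vartheta<1$ such that
\begin{equation}\label{eq:harris}
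|P^n\phi|\le C\vartheta^n(1+\mathcal V)\|\phi\|_\infty
\end{equation}
for all bounded $\phi$ with mean zero on $F\times F$.

\step{6}
Let $\varphi_n$ be the composition of $n$ independent holonomies with this law.
Let $\phi_1,\phi_2,\dots$ be the nonconstant orthonormal Neumann eigenfunctions of $F$.
By Weyl's law the $k$-th eigenvalue is comparable to $k^{2/d}$, and by Sobolev embedding $\|\phi_k\|_\infty$ grows at most polynomially.
Since $\mathcal V$ is integrable, \eqref{eq:harris} gives
\[
\E\,\langle\phi_k,\phi_l\circ\varphi_n\rangle^2=\iint\phi_k(x)\phi_k(y)\,P^n(\phi_l\otimes\phi_l)(x,y)\,dx\,dy\le C\vartheta^n\|\phi_k\|_\infty^2\|\phi_l\|_\infty^2.
\]
The sum over $k,l\le N$ is thus at most $C\vartheta^nN^{n_0}$, for a fixed $n_0$.

Put $N_n=\lceil\vartheta^{-n/(2n_0)}\rceil$ and $M_n^2=\sum_{k,l\le N_n}\langle\phi_k,\phi_l\circ\varphi_n\rangle^2$.
Then $\sum_n\vartheta^{-n/4}\,\E M_n^2<\infty$, so almost surely $M_n=O(\vartheta^{n/8})$.
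Fix a sequence of loops for which this holds.
Let $f_0,f\in H^1(F)$, where $f_0$ has mean zero.
Truncating both functions at the mode $N_n$, and using that $\varphi_n$ preserves volume, we obtain
\[
|\langle f_0,f\circ\varphi_n\rangle|\le\big(M_n+CN_n^{-1/d}\big)\|f_0\|_{H^1}\|f\|_{H^1}.
\]
This is \eqref{eq:mix} at integer times.
For $n\le t<n+1$, the maps $\varphi_t\circ\varphi_n^{-1}:F\to F_t$ preserve volume and have uniformly bounded derivatives.
So \eqref{eq:mix} holds for all $t$.
\end{proof}

\begin{remark}
No faster rate is possible when the velocity is uniformly Lipschitz.
Indeed, $\|f_t\|_{H^1}$ then grows at most exponentially, while $\|f_0\|_{L^2}^2\le\|f_t\|_{H^{-1}}\|f_t\|_{H^1}$. \qedremark
\end{remark}

\section{Conclusion}

We have used the bundle description of \cite{JV12} to turn Kelvin's question into the computation of a holonomy group, and we have carried out this computation for two devices.
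For planar flows, and for flows with compactly supported vorticity, the circulation theorem is the only constraint on what they can approximately achieve.
Several questions are left open.

{\bf Other stirrers:}
The container in Theorem \ref{thm:wall} is arbitrary apart from having connected boundary, but Theorem \ref{thm:ball} depends on the symmetry of two concentric spheres.
We expect density for rigid bodies and containers of general shape, but have not proved it.

{\bf Vorticity at the wall:}
When $d\ge3$ and the vorticity reaches $\partial F$, Theorem \ref{thm:main} controls the particles on compact sets but gives no estimate for the velocity.
Such an estimate would require more information about the holonomy at the boundary.

{\bf Periodic protocols:}
The path in Theorem \ref{thm:mix} is a typical sample of a random sequence of loops.
We do not know whether a single loop, repeated periodically, can mix exponentially.

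\appendix

\section{Standard results}\label{app}

\subsection{Div-curl estimates}\label{app:divcurl}
For $j\ge1$, $0<\gamma<1$ and a one-form $\alpha$ on $\Fb$,
\[
\|\Pj\alpha\|_{C^{j,\gamma}}\le C\big(\|d\alpha\|_{C^{j-1,\gamma}}+\|\alpha\|_{L^2}\big).
\]
The constant is uniform over compact smooth families of domains.
For $d<p<\infty$, the same estimate holds with $W^{1,p}$ and $L^p$ in place of the two H\"older spaces.
See \cite[Chapter 7]{Mor66} and \cite{Sch95}.
When $\alpha=u^\flat$ with $u\in\g$, the $L^2$ norm may be replaced by the sum of the absolute circulations of $u$ around closed curves in $F$ generating $H_1(F;\R)$.
This follows by compactness, since a curl-free element of $\g$ with no circulation is zero.

\subsection{The Neumann-to-Dirichlet map}\label{app:DN}
On functions of mean zero, the map $f\mapsto\Phi_f|_{\partial F}$ agrees modulo constants with a classical pseudodifferential operator of order $-1$ and principal symbol $|\xi|^{-1}$; see \cite[Chapter 7]{Tay11}.
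If $\mathcal T$ is a classical operator of order zero with principal symbol $t$, and $d\theta\ne0$ on the support of $\chi$, then $e^{-i\lambda\theta}\mathcal T(\chi e^{i\lambda\theta})\to t(x,d\theta)\chi$ uniformly on that support as $\lambda\to\infty$.

\subsection{Harris' theorem}\label{app:harris}
We use the form given in \cite[Theorem 1.2]{HM11}.
Let $P$ be a Markov kernel and let $\mathcal V\ge0$ satisfy $P\mathcal V\le\gamma\mathcal V+b$ with $0<\gamma<1$.
Suppose that for some $R_0>2b/(1-\gamma)$, the measures $P(x,\cdot)$ with $\mathcal V(x)\le R_0$ all dominate one nonzero measure.
Then $P$ has a unique invariant probability measure $\pi$.
Moreover, there are $C>0$ and $\vartheta<1$ such that $|P^n\phi-\pi(\phi)|\le C\vartheta^n(1+\mathcal V)\|\phi\|_\infty$ for all bounded measurable $\phi$.

\end{document}
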